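\documentclass[12pt, a4paper]{amsart}

\usepackage{amssymb, amsmath, amsthm, enumerate}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\| #1\right\|}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\title[Counting nonlinear Roth configurations]{An almost polynomial count in the nonlinear Roth theorem to squarefree moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

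\begin{document}

\begin{abstract}
We show that if $q$ is squarefree, then a subset of $\Z/q\Z$ of density $\delta$ contains at least $\exp(-(\log 1/\delta)^{1+o(1)})q^2$ configurations $x,x+y,x+y^2$, where the $o(1)$ tends to zero with $\delta$, uniformly in $q$. The exponent $1$ is best possible. In particular, to these moduli there is no analogue of Behrend's sets with few three-term progressions. The main new idea is a slice rank argument which treats many different primes at once. It is carried out on a small tree, which we map into the fields $\F_p$ by means of a sum-product estimate.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{introduction}

Peluse and Prendiville \cite{PP1} proved that a subset of $\{1,\dots,N\}$ with no nontrivial \emph{nonlinear Roth configuration}
\begin{equation}\label{config}
x,\ x+y,\ x+y^2
\end{equation}
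has density $O((\log\log N)^{-c})$, and in \cite{PP2} they improved this to $O((\log N)^{-c})$. The true order of magnitude is unknown, and the two classical relatives of \eqref{config} suggest different answers. For three-term arithmetic progressions, Behrend's construction \cite{Behrend} shows that polynomial bounds are false. For the pattern $x,x+y^2$, a quasipolynomial bound of Green and Sawhney \cite{GS} has recently been followed by a power saving \cite{OpenAI}.

The inverse theorems of \cite{PP1, PP2} say that the number of configurations \eqref{config} in a set is governed by the distribution of the set in intervals and in congruence classes. This leads to a local problem: \emph{how few configurations can a subset of $\Z/q\Z$ of density $\delta$ contain, if $q$ is allowed to depend on $\delta$?} When $q$ is a large prime the count is about $\delta^3q^2$, by work of Bourgain and Chang \cite{BC}; see also \cite{PeluseThree, DLS}, and \cite{BB} for moduli all of whose prime factors are large. Such asymptotics fail when $q$ has many small prime factors, the basic example being the product of all primes up to some height. We know of no published lower bound for such moduli which is better than exponentially small in a power of $1/\delta$. In this paper we obtain an almost polynomial bound for every squarefree modulus.

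\begin{theorem}\label{main}
There is an absolute constant $C$ for which the following holds. Let $q$ be squarefree, let $L\geq 10$, and let $A\subset\Z/q\Z$ satisfy $|A|\geq e^{-L}q$. Then
\begin{equation}\label{main bound}
\#\{(x,y): x,\ x+y,\ x+y^2\in A\}\geq q^2\exp\left(-L\,e^{C(\log\log L)^2}\right).
\end{equation}
\end{theorem}

\begin{remark}
The right-hand side of \eqref{main bound} is $q^2\exp(-L^{1+o(1)})$. The left-hand side never exceeds $|A|^2$, so the exponent $1$ cannot be lowered. By contrast, Behrend's construction gives sets of density $e^{-L}$, to any large prime modulus, with at most $q^2\exp(-cL^2)$ three-term arithmetic progressions.
\end{remark}

Since Theorem \ref{main} counts configurations, it allows one to discard a large and arbitrary set of differences.

\begin{corollary}\label{density cor}
Let $q$ be squarefree and sufficiently large, and let $Y\subset\Z/q\Z$ have at most $q^{1/2}$ elements. If $A\subset\Z/q\Z$ contains no configuration \eqref{config} with $y\notin Y$, then for some absolute constant $C'$ we have
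\[
|A|\leq q\exp\left(-e^{-C'(\log\log\log q)^2}\log q\right).
\]
\end{corollary}

Indeed, for $L=e^{-(C+1)(\log\log\log q)^2}\log q$ the right-hand side of \eqref{main bound} exceeds $q^{3/2}\geq q|Y|$.

Our original aim was a bound of the same strength for subsets of $\{1,\dots,N\}$. We have not achieved this, and we prove no new density bound in the integers. The two remaining obstacles are described in \S\ref{obstacles}.

The proof of Theorem \ref{main} uses the slice rank method, which originates in the work of Croot, Lev and Pach \cite{CLP} and Ellenberg and Gijswijt \cite{EG}, and was formulated by Tao \cite{Tao}. That method normally draws its strength from polynomials over a field of fixed characteristic, whereas the factors of $\Z/q\Z$ all have different characteristics. We use instead a real tensor built from a tree. Its rank deficiency comes from the fact that a tree has more vertices than edges. The passage from such a deficiency to an exponential saving for tensor powers follows Blasiak et al.\ \cite{BCCGNSU}, and our tensor may be viewed as a three-variable version of the singular matrices used to bound the Sperner capacity of a directed cycle \cite{Blokhuis, CFGLS}. Lower bounds like \eqref{main bound} in general product spaces were studied by H\k{a}z{\l}a, Holenstein and Mossel \cite{HHM} under the name of same-set hitting. Our treatment of large primes rests on global hypercontractivity \cite{KLLM, KLM}, which was brought to polynomial configurations by Green and Sawhney \cite{GS}.

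In \S\ref{reduction sec} we deduce Theorem \ref{main} from four lemmas. The slice rank argument occupies \S\ref{slice sec}, and the trees it requires are built in \S\ref{labelling sec}. Together these give a lower bound for a weighted count. After proving a Fourier estimate in \S\ref{fourier sec}, we remove the weight in \S\ref{weight sec} and handle the large primes in \S\ref{large sec}.

\subsection{Notation}

\subsubsection{Standard conventions}
We put $[m]:=\{1,\dots,m\}$. Finite sets carry the uniform probability measure, with respect to which we take the averages $\E$ and the norms $\norm{\cdot}_r$. The statements $X\ll Y$ and $X=O(Y)$ mean that $|X|\leq CY$ for an absolute constant $C$. If $S$ is a subset of an abelian group, then $bS$ is the $b$-fold sumset $S+\dots+S$.

\subsubsection{Local conventions}
For a finite set of primes $\cP$, write $q_\cP:=\prod_{p\in\cP}p$ and
\[
G_\cP:=\prod_{p\in\cP}\F_p\cong\Z/q_\cP\Z.
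\]
The \emph{counting operator} on $G_\cP$ is
\[
\Lambda(f_0,f_1,f_2):=\E_{x,y\in G_\cP}f_0(x)f_1(x+y)f_2(x+y^2).
\]
It is the tensor product of the corresponding forms $\Lambda_p$ on the fields $\F_p$. Given probability measures $w_p$ on $\F_p$, we define $\Lambda_w$ in the same way, except that the coordinates $y_p$ are drawn independently from the $w_p$. We abbreviate $\Lambda(f,f,f)$ to $\Lambda(f)$, and similarly for $\Lambda_w$.

For $S\subset\cP$ and $a\in G_S$, the \emph{restriction} $f_{S,a}$ is the function $f(a,\cdot)$ on $G_{\cP\setminus S}$. Let $E_p$ denote averaging over the coordinate $p$, and set
\[
D_S:=\prod_{p\in S}(I-E_p),\qquad f^S:=D_S\prod_{p\in\cP\setminus S}E_pf.
\]
Then $f=\sum_Sf^S$ is an orthogonal decomposition. Given numbers $\eta_p$, we put $\eta_S:=\prod_{p\in S}\eta_p$ and define the \emph{noise operator} $T_\eta f:=\sum_S\eta_Sf^S$. Throughout, $\kappa_p:=p^{-1/20}$ and
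\begin{equation}\label{star norm}
\norm{f}_*^2:=\sum_{S\subset\cP}\kappa_S\norm{f^S}_2^2.
\end{equation}
Thus $|\E f|\leq\norm{f}_*\leq\norm{f}_2$. A nonnegative function $g$ is \emph{flat} if $\norm{g-\E g}_*\leq\frac14\E g$.

\subsection{An outline of our argument}

Primes larger than a fixed power of $L$ can be dealt with by Fourier analysis, after passing to a suitable congruence class. The simplest way to treat the other primes is to require that they divide $y$. This costs a factor $\exp(-L^{C})$, and our task is to avoid this cost.

\subsubsection{Trees}
Colour the vertices of a tree white and black, with adjacent vertices coloured differently, and label each edge $e$ with an element $y_e\in\F_p$. Suppose that the $y_e$ sum to zero at each white vertex, and that the $y_e^2-y_e$ sum to zero at each black vertex. The edges can then be placed in $\F_p$ so that each edge $e$ is the point $x+y_e$ of a configuration, whose other two points $x$ and $x+y_e^2$ are the next edges around the two endpoints of $e$. Nonzero labellings are possible because the label $1$ is permitted at a black leaf.

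We show that the $m$th power of this system of configurations has no configuration-free subset of density greater than $e^{-cm}$, where $c$ is polynomial in the reciprocal of the number of edges. This statement concerns the abstract tree only. We may therefore distribute the primes at random among $m$ blocks, and use a different labelling for each prime.

\subsubsection{Generic labels}
We need a small tree in which one edge can take any label. Starting from the leaves, the attainable labels are generated by addition, by the map $y\mapsto y^2+y$ and by solving quadratic equations. A sum-product estimate shows that these operations fill $\F_p$ in $O(\log\log p)$ rounds. The outcome is a lower bound for $\Lambda_w$, where each $w_p$ is at least $L^{-o(1)}$ times the uniform measure.

\subsubsection{Analytic continuation}
Interpolating linearly between $w_p$ and the uniform measure turns the count into a polynomial in one variable. We show that this polynomial is bounded in a complex region which does not depend on the number of primes. If the uniform count were very small, then positivity would make the polynomial very small on a little disc. The three circles theorem would then carry this smallness to the weighted count.

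\subsubsection{What is missing over the integers}\label{obstacles}
First, the weights $w_p$ have atoms, which arise from the labels $0$ and $1$. Modulo $p$ an atom has density at most $p$, which is harmless. Modulo a high power of $p$ the density is too large, and this is one reason for taking $q$ squarefree. Second, our averaging argument needs a complete set of residues modulo the product of the primes up to $L^{C}$, and an interval of length $\exp(L^{1+o(1)})$ does not contain one.

\section{The reduction to primes of moderate size}\label{reduction sec}

Here we state four lemmas and derive Theorem \ref{main} from them. Given a large real number $P$, put
\[
H:=(\log P)^{1000}.
\]
Call a prime $p\leq P$ \emph{regular} if $p>4H$ and there is a quadratic non-residue $\ell$ modulo $p$ with $1\leq \ell\leq H$ and $\ell\equiv1\pmod 8$.

\begin{lemma}[Most primes are regular]\label{regular lemma}
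If $P$ is sufficiently large, then at most $P^{1/200}$ primes $p\leq P$ fail to be regular.
\end{lemma}

\begin{lemma}[Weighted count]\label{weighted lemma}
For each sufficiently large $P$ there is an integer $v$, with $20\leq v\leq\exp(O((\log\log P)^2))$, which has the following property. Let $\cP$ be a set of regular primes, let $L\geq1$, and let $B\subset G_\cP$ have density at least $e^{-L}$. Then there are probability measures $w_p$ on $\F_p$, with $w_p(y)\geq v^{-5}/p$ for all $y$, such that
\[
\Lambda_w(1_B)\geq\exp(-v^6L).
\]
\end{lemma}

In the next statement $p_0$ is an absolute constant, fixed in \S\ref{fourier sec}.

\begin{lemma}[Removing the weight]\label{removal lemma}
Let $P\geq p_0$, let $\cP$ be a set of primes in $[p_0,P]$, and let $0<s\leq1/2$. Suppose that the probability measures $w_p$ satisfy $w_p(y)\geq s/p$ for all $y\in\F_p$. Then for any $f:G_\cP\to[0,1]$ we have
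\[
\Lambda_w(f)\leq\bigl(e\Lambda(f)\bigr)^{\theta},\qquad\text{where }\theta:=\frac{s^{4096}}{2\log P}.
\]
\end{lemma}

\begin{lemma}[Large primes]\label{large lemma}
Let $L$ be sufficiently large and let $\cP$ be a finite set of primes, each exceeding $L^{100}$.
\begin{enumerate}[{\normalfont (i)}]
\item If $f:G_\cP\to[0,1]$ has mean at least $e^{-L}$, then it has a flat restriction $f_{S,a}$ of mean at least $\frac12e^{-L}$, with $q_S\leq e^{40L}$.
\item Any flat functions $g_0,g_1,g_2$ on $G_\cP$ satisfy $\Lambda(g_0,g_1,g_2)\geq\frac12\prod_j\E g_j$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main} given Lemmas \ref{regular lemma}--\ref{large lemma}]
The hypothesis persists when $L$ is increased, so after enlarging $C$ we may assume that $L$ is sufficiently large. Put $P:=(2L)^{100}$. Divide the prime factors of $q$ into three sets: $\cP_1$ consists of the regular primes, $\cP_2$ of the primes exceeding $P$, and $\cP_0$ of the rest. Lemma \ref{regular lemma} gives $q_{\cP_0}\leq P^{\sqrt{2L}}\leq e^L$.

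Some restriction of $A$ to a residue class modulo $q_{\cP_0}$ is a set $A'\subset G_{\cP_1}\times G_{\cP_2}$ of density at least $e^{-L}$. By counting only those $x$ in this class, and those $y$ divisible by $q_{\cP_0}$, we see that
\[
\Lambda(1_A)\geq e^{-2L}\Lambda(1_{A'}).
\]

For at least a proportion $e^{-2L}$ of the points $x\in G_{\cP_1}$, the fibre $1_{A'}(x,\cdot)$ has mean at least $e^{-2L}$. Apply Lemma \ref{large lemma}(i), with $2L$ in place of $L$, to each of these fibres. There are at most $e^{160L}$ pairs $(S,a)$ with $q_S\leq e^{80L}$. Hence a single pair $(S,a)$ serves for all $x$ in a set $B\subset G_{\cP_1}$ of density at least $e^{-162L}$.

Now count those configurations whose three points lie in $B$ modulo $q_{\cP_1}$ and equal $a$ modulo $q_S$. Applying Lemma \ref{large lemma}(ii) on $G_{\cP_2\setminus S}$, we obtain
\[
\Lambda(1_{A'})\geq\Lambda(1_B)\cdot q_S^{-2}\cdot\tfrac1{16}e^{-6L}\geq e^{-167L}\Lambda(1_B).
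\]
Finally, Lemma \ref{weighted lemma} and Lemma \ref{removal lemma}, the latter with $s=v^{-5}$, give
\[
\Lambda(1_B)\geq\exp\left(-v^{O(1)}L\log P\right).
\]
Since $\log\log P\ll\log\log L$, this proves \eqref{main bound}.
\end{proof}

\section{Slice rank on a tree}\label{slice sec}

Throughout this section $\cT$ is a finite tree whose vertices are properly coloured white and black. We denote its set of \emph{edges} by $V$, assume that $v:=|V|\geq20$, and distinguish one edge $e^*$. Fix a cyclic ordering of the edges at each vertex. For $e\in V$, let $\alpha e$ be the successor of $e$ at its white endpoint, and let $\beta e$ be the successor of $e$ at its black endpoint.

Both $\alpha$ and $\beta$ are permutations of $V$. Their cycles correspond to the vertices of $\cT$, so between them they have $v+1$ cycles. Since $\cT$ is connected, they generate a transitive group. In particular, no edge is fixed by both.

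For a word $\be=(e_1,\dots,e_m)\in V^m$ and a set $I\subset[m]$, let $\alpha_I\be$ be the word obtained by applying $\alpha$ to the letters in the positions $I$. Define $\beta_I\be$ likewise.

Recall that the \emph{slice rank} of a trilinear form is the least number of terms needed to write it as a sum of products of a linear form in one argument and a bilinear form in the other two. It does not increase when the arguments are restricted to subspaces. We use Tao's lemma \cite{Tao}, which states that the form $\sum_{x\in X}g_0(x)g_1(x)g_2(x)$ has slice rank $|X|$.

\begin{lemma}\label{slice lemma}
If $X\subset V^m$ has density greater than $2e^{-m/(2v^2)}$, then there exist $\be\in X$ and a nonempty set $I\subset[m]$ with $\alpha_I\be,\beta_I\be\in X$.
\end{lemma}

\begin{proof}
Define a trilinear form on $\R^V$ by
\[
\tau(g_0,g_1,g_2):=\sum_{e\in V}g_1(e)\bigl(g_0(e)g_2(e)-g_0(\alpha e)g_2(\beta e)\bigr).
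\]
Evaluate $\tau^{\otimes m}$ at the indicator functions of three words. The result is $(-1)^{|I|}$ if the words are $\alpha_I\be,\be,\beta_I\be$ for some $\be$ and $I$, and is zero otherwise. Here the words determine $I$, because no edge is fixed by both $\alpha$ and $\beta$. If the conclusion fails, then $\tau^{\otimes m}$ is the diagonal form on functions supported in $X$, so its slice rank is at least $|X|$.

On the other hand, $\tau(g_0,g_1,g_2)=0$ whenever $g_0$ is $\alpha$-invariant and $g_2$ is $\beta$-invariant. These two spaces of invariant functions have dimensions summing to $v+1$, so their codimensions $r_0$ and $r_2$ satisfy $r_0+r_2=v-1$. Extend a basis of each space to a basis of $\R^V$, and call the added vectors \emph{new}. Taking tensor products gives two bases of $\R^{V^m}$.

Let $u_0$ and $u_2$ belong to these respective bases, with $n_0$ and $n_2$ new factors. If $\tau^{\otimes m}(u_0,\cdot,u_2)$ is not identically zero, then in each position at least one of $u_0,u_2$ has a new factor. Thus $n_0+n_2\geq m$, and so for some $j\in\{0,2\}$ we have
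\begin{equation}\label{many new}
n_j\geq\frac{r_j+1/2}{v}\,m.
\end{equation}
By Hoeffding's inequality, for each $j$ at most $v^me^{-m/(2v^2)}$ basis vectors $u_j$ satisfy \eqref{many new}. Expand $\tau^{\otimes m}$ in the two bases, and assign each nonzero term to one of its two basis vectors which satisfies \eqref{many new}. The terms assigned to a given vector form a single slice. Hence the slice rank is at most $2v^me^{-m/(2v^2)}<|X|$, a contradiction.
\end{proof}

At a small cost we can force the distinguished edge to be used many times.

\begin{lemma}\label{many uses}
Let $m\geq v^5$ and let $X\subset V^m$ have density at least $e^{-m/(8v^2)}$. Then there exist $\be$ and $I$ such that $\alpha_I\be,\be,\beta_I\be\in X$ and
\begin{equation}\label{star count}
\#\{i\in I:e_i=e^*\}\geq v^{-5}m.
\end{equation}
\end{lemma}

\begin{proof}
The \emph{type} of a word is the list of the multiplicities of its letters. There are at most $(m+1)^v$ types, and a Hamming ball of radius $m/v^4$ contains at most $\exp((1+5\log v)m/v^4)$ words. As $v\geq20$ and $m\geq v^5$, neither quantity exceeds $e^{m/(8v^2)}$. Passing to the most popular type and then selecting words greedily, we find $X'\subset X$ of density at least $e^{-3m/(8v^2)}$ whose words share a type and differ pairwise in more than $m/v^4$ positions.

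Apply Lemma \ref{slice lemma} to $X'$. At least one of $\alpha_I\be$ and $\beta_I\be$ differs from $\be$, so $|I|>m/v^4$. Put $n(e):=\#\{i\in I:e_i=e\}$. Since $\alpha_I\be$ has the same type as $\be$, the function $n$ is $\alpha$-invariant. For the same reason it is $\beta$-invariant, and so it is constant by transitivity. Therefore $n(e^*)=|I|/v$.
\end{proof}

Call a labelling $y:V\to\F_p$ \emph{balanced} if
\begin{equation}\label{balance}
\sum_{e\ni u}y(e)=0\quad(u\text{ white}),\qquad\sum_{e\ni u}\bigl(y(e)^2-y(e)\bigr)=0\quad(u\text{ black}).
\end{equation}
We say that $\cT$ is \emph{universal for $p$} if for every $z\in\F_p$ it has a balanced labelling with $y(e^*)=z$.

\begin{lemma}[Universal trees give weighted counts]\label{averaging lemma}
Suppose that $\cT$ is universal for each $p\in\cP$. Let $L\geq1$ and let $B\subset G_\cP$ have density at least $e^{-L}$. Then there are probability measures $w_p$, with $w_p(y)\geq v^{-5}/p$ for all $y$, such that $\Lambda_w(1_B)\geq\exp(-v^6L)$.
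\end{lemma}

\begin{proof}
For each $p\in\cP$ and $z\in\F_p$, fix a balanced labelling $y_{p,z}$ with $y_{p,z}(e^*)=z$. There is a map $x_{p,z}:V\to\F_p$ satisfying
\begin{equation}\label{positions}
\begin{split}
x_{p,z}(\alpha e)&=x_{p,z}(e)-y_{p,z}(e),\\
x_{p,z}(\beta e)&=x_{p,z}(e)-y_{p,z}(e)+y_{p,z}(e)^2.
\end{split}
\end{equation}
To construct it, give $e^*$ the value $0$ and visit the vertices in order of distance from $e^*$. On arrival at a vertex, exactly one of its edges has a value. We assign values to the others by following \eqref{positions} around the cycle, which closes up because of \eqref{balance}.

For each $p$, choose $i_p\in[m]$ and $z_p,t_p\in\F_p$ uniformly at random, where $m:=\lceil v^5L\rceil$ and all choices are independent. Define a random map $\phi:V^m\to G_\cP$ by
\[
\phi(\be)_p:=t_p+x_{p,z_p}(e_{i_p}).
\]
Each $\phi(\be)$ is uniformly distributed. Hence, with probability at least $\frac12e^{-L}$, the set $\phi^{-1}(B)$ has density at least $\frac12e^{-L}\geq e^{-m/(8v^2)}$, and Lemma \ref{many uses} applies to it. There are $(2v)^m$ pairs $(\be,I)$, so some fixed pair satisfying \eqref{star count} has
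\begin{equation}\label{fixed pair}
\mathbb{P}\bigl(\phi(\alpha_I\be),\phi(\be),\phi(\beta_I\be)\in B\bigr)\geq\tfrac12e^{-L}(2v)^{-m}\geq\exp(-v^6L).
\end{equation}

For this pair put $x:=\phi(\alpha_I\be)$. Put $y_p:=y_{p,z_p}(e_{i_p})$ if $i_p\in I$, and $y_p:=0$ otherwise. By \eqref{positions}, the three points in \eqref{fixed pair} are $x$, $x+y$ and $x+y^2$. The $y_p$ are independent, and the translations $t_p$ make $x$ uniform and independent of $y$. Thus the probability in \eqref{fixed pair} is $\Lambda_w(1_B)$, where $w_p$ is the law of $y_p$. By \eqref{star count}, with probability at least $v^{-5}$ we have $i_p\in I$ and $e_{i_p}=e^*$. This event is independent of $z_p$, and on it $y_p=z_p$. Hence $w_p\geq v^{-5}/p$ everywhere.
\end{proof}

\section{A small universal tree}\label{labelling sec}

In this section we prove Lemmas \ref{regular lemma} and \ref{weighted lemma}. The first is a variant of Linnik's theorem on the least non-residue \cite{Linnik}, and has the same proof.

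\begin{proof}[Proof of Lemma \ref{regular lemma}]
Let $\mathcal{E}$ be the set of primes in $(4H,P]$ which are not regular. Put $u:=\lfloor2\log P/\log H\rfloor$, and let $\mathcal{N}\subset[1,P^2]$ consist of the products of $u$ distinct primes $\ell\leq H$ with $\ell\equiv1\pmod8$. The number $n$ of such primes is $\gg H/\log H$, so $n/u\geq H^{0.998}$ when $P$ is large. Hence
\[
|\mathcal{N}|=\binom nu\geq(n/u)^u\geq(P^2/H)^{0.998}.
\]
For each $p\in\mathcal{E}$, the set $\mathcal{N}$ avoids the $(p-1)/2$ non-residues modulo $p$. The large sieve \cite[Chapter 7]{IK} states that a set of integers in $[1,P^2]$ which avoids $\omega(p)$ classes modulo each prime $p\leq P$ has size at most $2P^2/\sum_{p\leq P}\frac{\omega(p)}{p-\omega(p)}$. Thus $|\mathcal{E}|\leq4P^2/|\mathcal{N}|\leq4HP^{0.004}$, and the lemma follows.
\end{proof}

Write $Q(x):=x^2+x$. The following sum-product estimate is proved by the argument of Elekes, Nathanson and Ruzsa \cite{ENR}.

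\begin{lemma}\label{sum product}
If $p$ is an odd prime and $S\subset\F_p$ is nonempty, then
\[
\max\{|S+S|,\ |Q(S)+Q(S)|\}\gg|S|\min\{|S|,\ p/|S|\}^{1/44}.
\]
\end{lemma}

\begin{proof}
For $N\leq p^2$, the number of incidences between at most $N$ points and at most $N$ lines in $\F_p^2$ is
\begin{equation}\label{incidence}
O\bigl(N^{22/15}+N^2/p\bigr).
\end{equation}
For $N\leq p^{5/4}$ this follows from Stevens and de Zeeuw \cite[Theorem 3]{SdZ}, whose bound $O(N^{22/15})$ is valid for $N\ll p^{15/11}$. For larger $N$ it follows from Vinh's bound $N^2/p+p^{1/2}N$ \cite{Vinh}.

Take $N:=|S+S|\,|Q(S)+Q(S)|$, and consider the $N$ points $(u,w-Q(u))$ with $u\in S+S$ and $w\in Q(S)+Q(S)$. For $a\in S$ and $c\in Q(S)$, the graph of
\[
u\mapsto Q(u-a)+c-Q(u)=-2au+a^2-a+c
\]
is a line containing at least $|S|$ of these points, one for each $u\in a+S$. These lines are distinct, and their number $|S||Q(S)|$ lies between $|S|^2/2$ and $N$. So \eqref{incidence} gives $N\gg\min\{|S|^{45/22},p^{1/2}|S|^{3/2}\}$, and we take square roots.
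\end{proof}

\begin{lemma}[Universal tree]\label{tree lemma}
For each sufficiently large $P$ there is a tree with $v$ edges, where $20\leq v\leq\exp(O((\log\log P)^2))$, which is universal for every regular prime.
\end{lemma}

\begin{proof}
Put $b:=\lceil3H\rceil$. We define rooted trees recursively. The tree $\cB_0$ is a single black vertex. The tree $\cW_k$ has a white root, joined to the roots of $b$ copies of $\cB_k$. The tree $\cB_{k+1}$ has a black root, joined to the roots of $b$ copies of $\cW_k$.

Fix a regular prime $p$, and note that $p>b$. Define subsets of $\F_p$ by $B_0:=\{0\}$ and
\[
S_k:=\{y:y-y^2\in B_k\},\qquad W_k:=bS_k,\qquad B_{k+1}:=b\,Q(W_k).
\]
All three sequences increase with $k$, and $S_0=\{0,1\}$. The following statements hold by induction on $k$.
\begin{itemize}
\item For each $t\in B_k$, the tree $\cB_k$ has a labelling which satisfies \eqref{balance} away from the root, and for which $\sum(y(e)^2-y(e))=t$ at the root.
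\item For each $w\in W_k$, the tree $\cW_k$ has a labelling which satisfies \eqref{balance} away from the root, and for which $\sum y(e)=w$ at the root.
\end{itemize}
Indeed, an edge leading down to a copy of $\cB_k$ may be given any label $y\in S_k$, since the sum $y-y^2$ can be arranged below it. An edge leading down to a copy of $\cW_k$ may be given any label $-w$ with $w\in W_k$, and it then contributes $Q(w)$ at its black endpoint.

We claim that
\begin{equation}\label{roots exist}
|S_{k+1}|\geq\tfrac12|Q(W_k)+Q(W_k)|.
\end{equation}
Let $\ell\equiv1\pmod8$ be a non-residue with $1\leq\ell\leq H$. For $t\in Q(W_k)+Q(W_k)$ and $r\in\{1,\ell\}$, put
\[
t_r:=rt+2\cdot\frac{7r+1}{8}.
\]
Here $(7r+1)/8$ is a positive integer not exceeding $r$, and $2=Q(1)$. So $t_r$ is a sum of at most $3r\leq b$ elements of $Q(W_k)$. Since $0\in Q(W_k)$, it lies in $B_{k+1}$. The equation $y-y^2=t_r$ has discriminant
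\[
1-4t_r=-r(4t+7),
\]
which is a square for at least one of the two values of $r$. One value of $r$ therefore works for at least half of the $t$. As $t\mapsto t_r$ is injective, \eqref{roots exist} follows.

Since $|W_0|=b+1$, the claim gives $|S_1|\geq b/4$. In general $W_k\supset S_k+S_k\supset S_k$, so the set $Q(W_k)+Q(W_k)$ contains both $Q(S_k+S_k)$ and $Q(S_k)+Q(S_k)$. The map $Q$ is at most two-to-one. By \eqref{roots exist} and Lemma \ref{sum product}, there is therefore an absolute constant $C_1$ such that
\[
|S_{k+1}|\geq|S_k|\min\{|S_k|,\ p/|S_k|\}^{1/88}\qquad\text{whenever }C_1\leq|S_k|\leq p/C_1.
\]
For large $P$ we have $b\geq4C_1$, so $|S_k|\geq C_1$ for all $k\geq1$. Until $|S_k|$ exceeds $p/C_1$, each step multiplies $\log|S_k|$ by at least $89/88$ if $|S_k|\leq p^{1/2}$, and otherwise multiplies $\log(p/|S_k|)$ by at most $87/88$. Hence $|S_d|\geq p/C_1$ for some $d\ll\log\log P$, which we may take to be independent of $p$.

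The Cauchy--Davenport theorem now gives $W_d=\F_p$. As $|Q(\F_p)|>p/2$, we also have $B_{d+1}=\F_p$. Form $\cT$ by joining the roots of $\cW_d$ and $\cB_{d+1}$ with an edge $e^*$. Any label $z$ on $e^*$ extends to a balanced labelling, because $-z\in W_d$ and $z-z^2\in B_{d+1}$. Finally $b\leq v\leq b^{2d+3}$ and $\log b\ll\log\log P$.
\end{proof}

Lemma \ref{weighted lemma} follows on combining Lemmas \ref{averaging lemma} and \ref{tree lemma}.

\section{A Fourier estimate}\label{fourier sec}

Define trilinear forms on the functions $\F_p\to\C$ by
\[
U_p(f_0,f_1,f_2):=\E f_0\,\E f_1\,\E f_2,\qquad R_p:=\Lambda_p-U_p,
\]
and put $R_S:=\bigotimes_{p\in S}R_p$. Notice that $R_p(f_0,f_1,f_2)$ vanishes if $f_2$ is constant, or if $f_0$ and $f_1$ are both constant. For a single prime, a power saving for $R_p$ is due to Bourgain and Chang \cite{BC}, and a stronger one than ours is proved in \cite{DLS}. We need a version for tensor products.

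\begin{lemma}\label{local bound}
Put $\lambda_p:=\sqrt2\,p^{-1/8}$. For any finite set $S$ of odd primes and any $f_j:G_S\to\C$ we have
\[
|R_S(f_0,f_1,f_2)|\leq\lambda_S\norm{f_0}_2\norm{f_1}_2\norm{f_2}_2.
\]
\end{lemma}

\begin{proof}
Let $\psi(x):=\prod_{p\in S}e^{2\pi ix_p/p}$ and write $f_j(x)=\sum_\xi\hat f_j(\xi)\psi(\xi x)$. Only invertible frequencies of $f_2$ contribute to $R_S$. Evaluating the Gauss sum over $y$, we find that
\[
R_S(f_0,f_1,f_2)=q_S^{-1/2}\sum_{s,a\in G_S}\hat f_0(-s)\hat f_1(a)K(s,a),
\]
where
\[
K(s,a):=\gamma(s-a)\,\psi\left(\frac{-a^2}{4(s-a)}\right)
\]
for a function $\gamma$ which is supported on the units and satisfies $|\gamma|\leq|\hat f_2|$. The operator norm of the matrix $K$ obeys
\[
\norm{K}^4\leq\sum_{s,s',a,a'}K(s,a)\overline{K(s,a')}K(s',a')\overline{K(s',a)}.
\]
We parametrise this sum by $a$ and the four units
\[
b_1=s-a,\quad b_2=s-a',\quad b_3=s'-a',\quad b_4=s'-a,
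\]
which are subject only to $b_1+b_3=b_2+b_4$. Since $a'=a+b_1-b_2$, the phase is a polynomial in $a$ of degree at most two, in which $a^2$ has coefficient
\[
-\frac{b_1+b_3}4\left(\frac1{b_1b_3}-\frac1{b_2b_4}\right).
\]
This vanishes modulo $p$ only if $b_1+b_3=0$ or $\{b_1,b_3\}=\{b_2,b_4\}$ in $\F_p$. The sum over $a$ factorises over the primes, and the factor at $p$ is therefore at most
\begin{multline}\label{local weight}
p^{1/2}\sum_{c\in\F_p}1_{b_1+b_3=c=b_2+b_4}\\
+p\left(1_{b_1+b_3=0=b_2+b_4}+1_{b_1=b_2,\,b_3=b_4}+1_{b_1=b_4,\,b_2=b_3}\right)
\end{multline}
in absolute value, the equations being read in $\F_p$.

Select one of the indicators in \eqref{local weight} at each prime. It divides the $p$-components of $b_1,\dots,b_4$ into two pairs, and within a pair each component determines the other. Take one free variable for each pair. Then every free variable occurs in exactly two of the factors $|\gamma(b_i)|$, and each $b_i$ runs once over $G_S$ as its variables vary. The generalised Cauchy--Schwarz inequality \cite{Finner} bounds the sum of $\prod_i|\gamma(b_i)|$ by $(\sum_b|\gamma(b)|^2)^2\leq\norm{f_2}_2^4$.

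The coefficients in \eqref{local weight} sum to $p^{3/2}+3p\leq4p^{3/2}$. Hence $\norm{K}\leq\norm{f_2}_2\prod_{p\in S}\sqrt2\,p^{3/8}$, and the lemma follows from Parseval's identity.
\end{proof}

Fix $p_0\geq32$ such that $9\lambda_p\leq\kappa_p^2$ for all $p\geq p_0$. For the next lemma, recall the norm \eqref{star norm}.

\begin{lemma}\label{summed bound}
Let $\cP$ be a finite set of primes, each at least $p_0$, and let $f_j:G_\cP\to\C$. Then
\begin{equation}\label{error bound}
\Bigl|\Lambda(f_0,f_1,f_2)-\prod_j\E f_j\Bigr|\leq\norm{f_0}_*\norm{f_1}_*\norm{f_2-\E f_2}_*.
\end{equation}
Moreover, for any complex $u$ with $|u|\leq3$,
\begin{equation}\label{contraction}
\Bigl|\Bigl(\bigotimes_{p\in\cP}(U_p+uR_p)\Bigr)(f_0,f_1,f_2)\Bigr|\leq\norm{f_0}_2\norm{f_1}_2\norm{f_2}_2.
\end{equation}
\end{lemma}

\begin{proof}
By the vanishing properties of $R_p$, the form in \eqref{contraction} equals
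\[
\sum_{S\subset\cP}u^{|S|}\sum_{S_0\cup S_1=S}R_S\bigl(f_0^{S_0},f_1^{S_1},f_2^S\bigr).
\]
The inner sum has $3^{|S|}$ terms. By Lemma \ref{local bound} and Cauchy--Schwarz, the total is at most
\[
\Bigl(\sum_S(9\lambda)_S\norm{f_2^S}_2^2\Bigr)^{1/2}\Bigl(\sum_{S_0,S_1}(3\lambda)_{S_0\cup S_1}\norm{f_0^{S_0}}_2^2\norm{f_1^{S_1}}_2^2\Bigr)^{1/2}
\]
in absolute value. Since $(9\lambda)_S\leq\kappa_S$ and $(3\lambda)_{S_0\cup S_1}\leq\kappa_{S_0}\kappa_{S_1}$, this is at most $\prod_j\norm{f_j}_*$, which gives \eqref{contraction}. For \eqref{error bound}, take $u=1$ and omit the term $S=\emptyset$.
\end{proof}

\section{Removing the weight}\label{weight sec}

We work under the hypotheses of Lemma \ref{removal lemma}. Write $w_p=s/p+(1-s)\omega_p$, where $\omega_p$ is a probability measure on $\F_p$, and set
\[
\Omega_p(f_0,f_1,f_2):=\E_{x\in\F_p}\sum_{y\in\F_p}\omega_p(y)f_0(x)f_1(x+y)f_2(x+y^2).
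\]
The polynomial
\[
F(t):=\Bigl(\bigotimes_{p\in\cP}\bigl(t\Lambda_p+(1-t)\Omega_p\bigr)\Bigr)(f,f,f)
\]
satisfies $F(1)=\Lambda(f)$ and $F(s)=\Lambda_w(f)$.

\begin{lemma}[Boundedness off the real axis]\label{complex lemma}
If $0<t_0\leq1$ and $z\in\C$ satisfies $|z|\leq2^{-9}$, then $|F(t_0(1-z))|\leq1$.
\end{lemma}

\begin{proof}
We first decompose the form at a single prime, dropping the subscript $p$. For $J\subset\{0,1,2\}$, let $\Omega^J$ be obtained from $\Omega$ by replacing $f_j$ with $f_j-\E f_j$ when $j\in J$, and with $\E f_j$ otherwise. Each of the three points is uniformly distributed under $\Omega$, so $\Omega^\emptyset=U$ and $\Omega^J=0$ when $|J|=1$. Hence $\Omega-U$ is the sum of the four forms $\Omega^J$ with $|J|\geq2$. For $t=t_0(1-z)$ this gives
\begin{equation}\label{convex}
t\Lambda+(1-t)\Omega=(1-t_0)\Omega+\frac{t_0}2\bigl(U+2(1-z)R\bigr)+\frac{t_0}8\sum_{|J|\geq2}\bigl(U+8z\Omega^J\bigr),
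\end{equation}
which is a convex combination of six forms.

If $J=\{0,1\}$ and $\eps^2=8z$, then
\[
(U+8z\Omega^J)(f_0,f_1,f_2)=\Omega(T_\eps f_0,T_\eps f_1,T_0f_2),
\]
and similarly for the other pairs $J$. If $J=\{0,1,2\}$, then $U+8z\Omega^J$ is the average of $\Omega(T_\eps f_0,T_\eps f_1,T_\eps f_2)$ over the three cube roots $\eps$ of $8z$. In each case $|\eps|\leq1/4$, so $T_\eps$ is a contraction on $L^4$ by Lemma \ref{L4 lemma}.

It follows that \eqref{convex} is a convex combination of forms of two kinds. The first kind is $U+uR$, with $u=2(1-z)$. The second is $\Omega$ with an $L^4$-contraction applied to each argument. It therefore suffices to bound by $1$ any tensor product of such forms, evaluated at $(f,f,f)$.

Let $S$ be the set of primes at which the factor is of the second kind. Applying the contractions one coordinate at a time produces functions $f_0,f_1,f_2$ on $G_\cP$ with $\norm{f_j}_4\leq1$. Put $N_j(a):=\norm{(f_j)_{S,a}}_2$ for $a\in G_S$. On fixing the coordinates in $S$ and applying \eqref{contraction} to the others, we bound the tensor product by
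\[
\Bigl(\bigotimes_{p\in S}\Omega_p\Bigr)(N_0,N_1,N_2)\leq\prod_j\norm{N_j}_4\leq\prod_j\norm{f_j}_4\leq1.
\]
The first step here is H\"older's inequality.
\end{proof}

\begin{proof}[Proof of Lemma \ref{removal lemma}]
Put $\eta:=e\Lambda(f)$. We may assume that $\eta\leq1$. The number $F(t)$ is a weighted sum of the nonnegative quantities $\E_xf(x)f(x+y)f(x+y^2)$. When $|t-1|\leq1/(2P^2)$, the weight at the prime $p$ satisfies
\[
\left|\frac tp+(1-t)\omega_p(y_p)\right|\leq\frac{1+(p+1)|1-t|}p\leq\frac{1+1/P}p.
\]
There are at most $P$ primes, so $|F(t)|\leq\eta$ for such $t$.

Consider the entire function $\Phi(\zeta):=F(e^\zeta)$, and put $r:=2^{-12}$. We have just shown that $|\Phi(\zeta)|\leq\eta$ for $|\zeta|\leq1/(4P^2)$. By Lemma \ref{complex lemma}, we have $|\Phi|\leq1$ within distance $4r$ of the half-line $(-\infty,0]$. Hadamard's three circles theorem, with radii $1/(4P^2)$, $r$ and $4r$, gives
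\[
\max_{|\zeta|\leq r}|\Phi(\zeta)|\leq\eta^{\log4/\log(16rP^2)}\leq\eta^{1/(2\log P)}.
\]

Let $M_j$ be the maximum of $|\Phi|$ on the closed disc of radius $r$ about $-jr$. The next such disc lies within distance $2r$ of $-jr$. So the three circles theorem, with radii $r$, $2r$ and $4r$, gives $M_{j+1}\leq M_j^{1/2}$. The point $\log s$ lies in the disc with $j=\lfloor r^{-1}\log(1/s)\rfloor$, and for this $j$ we have $2^{-j}\geq s^{4096}$. Hence $F(s)\leq\eta^\theta$.
\end{proof}

\section{The large primes}\label{large sec}

\begin{proof}[Proof of Lemma \ref{large lemma}]
A flat function $g$ has $\norm{g}_*^2\leq\frac{17}{16}(\E g)^2$, so part (ii) follows from \eqref{error bound}.

For part (i), choose $(S,a)$ to maximise $q_S^{-1/40}\norm{f_{S,a}}_*$. Put $g:=f_{S,a}$ and $M:=\norm{g}_*\leq1$. Comparison with $S=\emptyset$ shows that $M\geq e^{-L}$ and $q_S\leq e^{40L}$. By maximality, for every $J\subset\cP\setminus S$ and $c\in G_J$ we have
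\begin{equation}\label{spread}
\norm{g_{J,c}}_*\leq q_J^{1/40}M.
\end{equation}

Let $k$ be an even integer in $[L,2L]$ and put $h:=T_\kappa(g-\E g)$. Since $0\leq g\leq1$ and $\E g\leq M$, H\"older's inequality gives
\begin{equation}\label{duality}
\norm{g-\E g}_*^2=\E(gh)\leq M^{1-1/k}\norm{h}_k\leq eM\norm{h}_k.
\end{equation}
Put $\eta_p:=2k\kappa_p$ and $\tilde h:=T_\eta(g-\E g)$, so that $h=T_{1/(2k)}\tilde h$. By Lemma \ref{hyper lemma},
\begin{equation}\label{hyper applied}
\norm{h}_k^k\leq\sum_{J\subset\cP\setminus S}\E_{c\in G_J}\bigl\|(D_J\tilde h)_{J,c}\bigr\|_2^k.
\end{equation}

As $p>L^{100}$, we have $\eta_p^2\leq16L^{-3}\kappa_p\leq L^{-2}\kappa_p$. The term $J=\emptyset$ is therefore at most $(M/L)^k$. For nonempty $J$, we have
\[
(D_J\tilde h)_{J,c}=\eta_J\,T_\eta\bigl((D_Jg)_{J,c}\bigr).
\]
The function $(D_Jg)_{J,c}$ is a signed sum of $2^{|J|}$ averages of restrictions $g_{J,c'}$. Using $\norm{T_\eta\,\cdot\,}_2\leq\norm{\cdot}_*$ and \eqref{spread}, we deduce that
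\[
\bigl\|(D_J\tilde h)_{J,c}\bigr\|_2\leq(2\eta)_J\,q_J^{1/40}M=M\prod_{p\in J}4kp^{-1/40}\leq Mq_J^{-1/80}.
\]
The $q_J$ are distinct integers exceeding $L^{100}$. So for large $L$, the bound \eqref{hyper applied} becomes
\[
\norm{h}_k^k\leq M^k\Bigl(L^{-k}+\sum_{n>L^{100}}n^{-k/80}\Bigr)\leq2(M/L)^k.
\]
Substituting in \eqref{duality} gives $\norm{g-\E g}_*^2\leq6M^2/L$. Since $M^2=(\E g)^2+\norm{g-\E g}_*^2$, it follows for large $L$ that $\E g\geq M/2$ and that $g$ is flat.
\end{proof}

\appendix

\section{Two inequalities for the noise operator}

Inequalities of the following kind are standard. We need one which allows complex parameters.

\begin{lemma}\label{L4 lemma}
If $\eps\in\C$ and $|\eps|\leq1/4$, then $\norm{T_\eps f}_4\leq\norm{f}_4$ for every $f:\F_p\to\C$.
\end{lemma}

\begin{proof}
The claim is clear if $\E f=0$, so we may assume that $f=1+X$ with $\E X=0$. Put $Y:=2\operatorname{Re}X+|X|^2$. Then
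\[
\E|1+X|^4=1+2\E|X|^2+\E Y^2.
\]
From $|X|^2\leq|Y|+2|X|$ we get $|X|^4\leq5(Y^2+|X|^2)$, whence
\[
\E|1+X|^4\geq1+\E|X|^2+\tfrac15\E|X|^4.
\]
On the other hand $Y^2\leq8|X|^2+2|X|^4$. Applying this with $\eps X$ in place of $X$ gives
\[
\E|1+\eps X|^4\leq1+10|\eps|^2\E|X|^2+2|\eps|^4\E|X|^4\leq\E|1+X|^4.\qedhere
\]
\end{proof}

The next lemma is a form of the hypercontractive inequality of Keller, Lifshitz and Marcus \cite{KLM}, with a weaker dependence on $k$. We include its short proof.

\begin{lemma}\label{hyper lemma}
Let $k\geq2$ be even and put $\rho:=1/(2k)$. Then every $f:G_\cP\to\R$ satisfies
\[
\norm{T_\rho f}_k^k\leq\sum_{J\subset\cP}\E_{c\in G_J}\norm{(D_Jf)_{J,c}}_2^k.
\]
\end{lemma}

\begin{proof}
We prove this more generally for $f$ with values in a real Hilbert space $\mathcal{H}$, by induction on $|\cP|$. The case $\cP=\emptyset$ is an identity.

Consider first a single coordinate, and write $f=a+X$ with $a=\E f$. Expand
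\[
|a+\rho X|^k=\bigl(|a|^2+2\rho\langle a,X\rangle+\rho^2|X|^2\bigr)^{k/2}
\]
as a polynomial in $\rho$. The coefficient of $\rho$ has mean zero. For $2\leq j\leq k$, the coefficient of $\rho^j$ is at most
\[
\binom kj|a|^{k-j}|X|^j\leq\binom kj\bigl(|a|^{k-2}|X|^2+|X|^k\bigr)
\]
in absolute value. Since $\sum_{j\geq2}\binom kj\rho^j\leq1$, we obtain
\begin{equation}\label{one coordinate}
\E|T_\rho f|^k\leq|a|^k+|a|^{k-2}\E|X|^2+\E|X|^k\leq\bigl(\E|f|^2\bigr)^{k/2}+\E|X|^k.
\end{equation}

In general, choose $p\in\cP$ and let $T'$ be the noise operator in the other coordinates. Apply \eqref{one coordinate} to $T'f$ in the coordinate $p$, and average over the remaining coordinates $x'$. This yields
\[
\norm{T_\rho f}_k^k\leq\E_{x'}\bigl(\E_{x_p}|T'f|^2\bigr)^{k/2}+\E_{x_p}\E_{x'}|T'D_{\{p\}}f|^k.
\]
For the first term, apply the induction hypothesis to $f$, regarded as a function of $x'$ with values in $L^2(\F_p;\mathcal{H})$. This produces the terms with $p\notin J$. For the second, apply it to $D_{\{p\}}f$ with $x_p$ fixed. This produces the terms with $p\in J$.
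\end{proof}

\begin{thebibliography}{99}

\bibitem{Behrend} F. A. Behrend, \emph{On sets of integers which contain no three terms in arithmetical progression}, Proc. Nat. Acad. Sci. U.S.A. \textbf{32} (1946), 331--332.

\bibitem{BB} V. Bergelson and A. Best, \emph{On the polynomial Szemer\'edi theorem in finite commutative rings}, arXiv:2303.17928.

\bibitem{BCCGNSU} J. Blasiak, T. Church, H. Cohn, J. A. Grochow, E. Naslund, W. F. Sawin and C. Umans, \emph{On cap sets and the group-theoretic approach to matrix multiplication}, Discrete Anal. (2017), Paper No. 3.

\bibitem{Blokhuis} A. Blokhuis, \emph{On the Sperner capacity of the cyclic triangle}, J. Algebraic Combin. \textbf{2} (1993), 123--124.

\bibitem{BC} J. Bourgain and M.-C. Chang, \emph{Nonlinear Roth type theorems in finite fields}, Israel J. Math. \textbf{221} (2017), 853--867.

\bibitem{CFGLS} A. R. Calderbank, P. Frankl, R. L. Graham, W.-C. W. Li and L. A. Shepp, \emph{The Sperner capacity of linear and nonlinear codes for the cyclic triangle}, J. Algebraic Combin. \textbf{2} (1993), 31--48.

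\bibitem{CLP} E. Croot, V. F. Lev and P. P. Pach, \emph{Progression-free sets in $\Z_4^n$ are exponentially small}, Ann. of Math. \textbf{185} (2017), 331--337.

\bibitem{DLS} D. Dong, X. Li and W. Sawin, \emph{Improved estimates for polynomial Roth type theorems in finite fields}, J. Anal. Math. \textbf{141} (2020), 689--705.

\bibitem{ENR} G. Elekes, M. B. Nathanson and I. Z. Ruzsa, \emph{Convexity and sumsets}, J. Number Theory \textbf{83} (2000), 194--201.

\bibitem{EG} J. S. Ellenberg and D. Gijswijt, \emph{On large subsets of $\F_q^n$ with no three-term arithmetic progression}, Ann. of Math. \textbf{185} (2017), 339--343.

\bibitem{Finner} H. Finner, \emph{A generalization of H\"older's inequality and some probability inequalities}, Ann. Probab. \textbf{20} (1992), 1893--1901.

\bibitem{GS} B. Green and M. Sawhney, \emph{New bounds for the Furstenberg--S\'ark\"ozy theorem}, arXiv:2411.17448.

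\bibitem{HHM} J. H\k{a}z{\l}a, T. Holenstein and E. Mossel, \emph{Product space models of correlation: between noise stability and additive combinatorics}, Discrete Anal. (2018), Paper No. 20.

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, American Mathematical Society, 2004.

\bibitem{KLLM} P. Keevash, N. Lifshitz, E. Long and D. Minzer, \emph{Hypercontractivity for global functions and sharp thresholds}, J. Amer. Math. Soc. \textbf{37} (2024), 245--279.

\bibitem{KLM} N. Keller, N. Lifshitz and O. Marcus, \emph{Sharp hypercontractivity for global functions}, arXiv:2307.01356.

\bibitem{Linnik} Yu. V. Linnik, \emph{A remark on the least quadratic non-residue}, C. R. (Doklady) Acad. Sci. URSS \textbf{36} (1942), 119--120.

\bibitem{OpenAI} OpenAI, \emph{A power saving for square-difference-free sets}, preprint (2026), \url{https://github.com/openai/math}.

\bibitem{PeluseThree} S. Peluse, \emph{Three-term polynomial progressions in subsets of finite fields}, Israel J. Math. \textbf{228} (2018), 379--405.

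\bibitem{PP1} S. Peluse and S. Prendiville, \emph{Quantitative bounds in the nonlinear Roth theorem}, Invent. Math. \textbf{238} (2024), 865--903.

\bibitem{PP2} S. Peluse and S. Prendiville, \emph{A polylogarithmic bound in the nonlinear Roth theorem}, Int. Math. Res. Not. (2022), 5658--5684.

\bibitem{SdZ} S. Stevens and F. de Zeeuw, \emph{An improved point-line incidence bound over arbitrary fields}, Bull. Lond. Math. Soc. \textbf{49} (2017), 842--858.

\bibitem{Tao} T. Tao, \emph{A symmetric formulation of the Croot--Lev--Pach--Ellenberg--Gijswijt capset bound}, blog post (2016). The lemma is also proved in \cite{BCCGNSU}.

\bibitem{Vinh} L. A. Vinh, \emph{The Szemer\'edi--Trotter type theorem and the sum-product estimate in finite fields}, European J. Combin. \textbf{32} (2011), 1177--1181.

\end{thebibliography}

\end{document}
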